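\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)},ref={\rm\arabic*}}
\numberwithin{equation}{section}

\newtheorem{theon}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\H{{\rm H}}
\def\m{{\mathfrak m}}
\def\lra{\longrightarrow}

\title[Fano fourfolds without free rational curves]
{Smooth Fano fourfolds without free rational curves in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth Fano fourfolds of Picard rank one in characteristic~$2$
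which contain no free rational curve, and none of whose smooth Fano
deformations is separably rationally connected. They have $\chi(\O)=0$, have no
anticanonical divisor, and lift neither to characteristic zero nor modulo~$4$.
For each of these last properties, four is the smallest possible dimension of a
smooth Fano variety. The construction also gives Fano $n$-folds of index $n-3$
without free rational curves for all $n\geq 4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth projective variety $X$ over an algebraically closed field is called
\emph{Fano} if $\omega_X^{-1}$ is ample. A non-constant morphism
$g\colon\P^1\to X$ is \emph{free} if $g^*T_X$ is globally generated, and
\emph{very free} if $g^*T_X$ is ample. A free curve exists if and only if $X$ is
separably uniruled, and a very free curve exists if and only if $X$ is separably
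rationally connected; see \cite[Theorems IV.1.9 and IV.3.7]{Kol96}. In
characteristic zero, every Fano variety contains very free curves by the work of
Campana \cite{Cam92} and Koll\'ar, Miyaoka and Mori \cite{KMM92}, and has
$\H^i(X,\O_X)=0$ for $i>0$ by Kodaira vanishing.

In positive characteristic, Koll\'ar found \emph{singular} Fano varieties that
are not separably uniruled \cite{Kol95}, \cite[Section V.5]{Kol96}, and asked
whether smooth Fano varieties are always separably rationally connected. This is
true for general Fano hypersurfaces \cite{Zhu11} and general Fano complete
intersections \cite{CZ14}; see \cite{She10, Tia15, STZ22} for further results.
As for cohomology, Kodaira vanishing can fail on smooth Fano varieties in every
positive characteristic \cite{LR97, Tot19}. The smallest examples in those
papers are sixfolds in characteristic $2$.

In low dimension, by contrast, the theory closely follows that over the complex
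numbers. Kawakami and Tanaka \cite{KT} proved that smooth Fano threefolds, like
del Pezzo surfaces, lift to the Witt vectors and satisfy Akizuki--Nakano
vanishing. In particular, a Fano variety of dimension at most three has
$\H^i(\O)=0$ for $i>0$, has an anticanonical divisor, and admits no non-zero map
from an ample line bundle to its cotangent bundle.

The problem considered here is what happens in dimension four, the first
dimension beyond the reach of classification. We show that all the properties
just listed fail there, and that Koll\'ar's question has a negative answer for
fourfolds.

\begin{theon}\label{main1}
Let $k$ be an algebraically closed field of characteristic $2$. There exists a
smooth Fano fourfold $X$ over $k$, with $(-K_X)^4=2$ and
$\Pic(X)\cong\Z\oplus(\Z/2)^6$, such that:
\begin{enumerate}
\item there is a non-zero map $\omega_X^{-2}\to\Omega^1_X$, and $X$ contains no
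free rational curve;
\item $\H^3(X,\O_X)\cong k$, and $\H^i(X,\O_X)=0$ for $i\neq 0,3$;
\item $\H^0(X,\omega_X^{-1})=0$;
\item $X$ lifts neither to characteristic zero nor to $W_2(k)$.
\end{enumerate}
\end{theon}

Separable rational connectedness is an open condition in smooth proper families.
In view of the results on complete intersections, one could therefore still hope
that it holds for a general member of each family of Fano fourfolds. This is
false too.

\begin{theon}\label{main2}
Let $\mathcal X\to T$ be a smooth proper family of Fano fourfolds over a
connected scheme $T$, having a fourfold as in Theorem~\ref{main1} among its
geometric fibres. Then every geometric fibre has positive characteristic, and no
geometric fibre is separably rationally connected.
\end{theon}

The fourfolds of Theorem~\ref{main1} belong to a series of varieties on which we
can describe all line bundles and their intermediate cohomology.

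\begin{theon}\label{main3}
Let $k$ be an algebraically closed field of characteristic $2$, and let
$n\geq 3$. There exist a smooth projective $n$-fold $X$ over $k$ and an ample
line bundle $L$ on $X$, with $c_1(L)^n=2$ and $\omega_X\cong L^{3-n}$, such
that:
\begin{enumerate}
\item\label{m3a} $\Pic(X)\cong\Z L\oplus(\Z/2)^{n+2}$;
\item\label{m3b} for $0<i<n$ and $M\in\Pic(X)$, the space $\H^i(X,M)$ has
dimension $1$ if $M\cong L^{-i}$ or $M\cong L^{3-i}$, and is zero otherwise;
\item\label{m3c} $h^0(X,L)=0$ and $h^0(X,L^2)=n+2$;
\item\label{m3d} there is a non-zero map $L^2\to\Omega^1_X$, and $X$ contains no
free rational curve.
\end{enumerate}
\end{theon}

The variety $X$ is the quotient of a quartic hypersurface in $\P^{n+1}$ by the
derivation $D=\sum x_i^2\,\partial/\partial x_i$. The quartic has equation
$Dc=0$, where $c$ is a general cubic form. The foliation defined by $D$ is
singular only at the finitely many $\F_2$-points, which the quartic avoids. The
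main calculation shows that, away from these points, the invariant quartics
already separate tangent vectors on the quotient of $\P^{n+1}$. Thus $X$ is
smooth, whatever the singularities of the quartic, and the degree four is low
enough for $X$ to be Fano when $n=4$. The cohomology of $X$ is then computed by
regarding $D$ as the differential of a complex.

The ingredients have a history. The foliation is the characteristic $2$ version,
in any dimension, of the one on $\P^3$ used by Hirokado \cite{Hir99} to obtain a
non-liftable Calabi--Yau threefold. Quotients by vector fields were studied by
Rudakov and Shafarevich \cite{RS76} and Ekedahl \cite{Eke87}, and Maddock
\cite{Mad16} used them to construct irregular del Pezzo surfaces over imperfect
fields. Avoiding the singularities of a quotient by cutting it with
hypersurfaces is the method of Godeaux and Serre \cite{Ser58}. The use of a
positive subsheaf of the differential forms to exclude free curves is due to
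Koll\'ar \cite{Kol95}.

We obtain fourfolds only in characteristic $2$, and prove nothing about their
existence in odd characteristic. Our assertion that dimension four is optimal
refers to parts (2), (3) and (4) of Theorem~\ref{main1} and to the existence of
an ample subsheaf of $\Omega^1_X$. Free curves on threefolds are not discussed.

\subsection*{Notation and conventions}

Unless stated otherwise, $k$ is an algebraically closed field of characteristic
$2$ and $n\geq 3$ is an integer. We write $\P=\P^{n+1}_k$ and
$S=k[x_0,\dots,x_{n+1}]$. The degree $m$ part of a graded module $N$ is $N_m$.

A lifting of $X$ to characteristic zero is a smooth proper scheme with special
fibre $X$ over a local domain of characteristic zero with residue field $k$. If
$X$ is Fano, then a formal lifting over a complete Noetherian local ring is
algebraisable, since the ample bundle $\omega_X^{-1}$ lifts.

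\section{Geometry of the quotient}\label{sec:quot}

Let $D$ be the $k$-derivation of $S$ with $Dx_i=x_i^2$ for all $i$. It has
degree $1$. In characteristic $2$ the square of a derivation is a derivation,
and $D^2x_i=D(x_i^2)=0$; hence $D^2=0$. By localisation, $D$ defines $k$-linear
maps of sheaves $\O_\P(m)\to\O_\P(m+1)$ for all $m\in\Z$.

For $i\neq j$, put
\[ p_{ij}=D(x_ix_j)=x_ix_j(x_i+x_j),\qquad U_{ij}=\{p_{ij}\neq0\}\subset\P. \]
All the $p_{ij}$ vanish at a point if and only if its non-zero coordinates are
equal to each other. So the affine open sets $U_{ij}$ cover
$U=\P\setminus\P^{n+1}(\F_2)$. Let $Y$ be the topological space $U$ with the
sheaf of rings
\[ \O_Y=\ker\bigl(D\colon\O_U\to\O_U(1)\bigr), \]
let $\pi\colon U\to Y$ be the natural morphism, and put
\[ L=\ker\bigl(D\colon\O_U(1)\to\O_U(2)\bigr),\qquad V=D(S_3)\subset S_4. \]
The purpose of this section is to prove the following.

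\begin{prop}\label{prop:quot}
\leavevmode
\begin{enumerate}
\item\label{qa} $Y$ is a smooth variety of dimension $n+1$, and $\pi$ is finite
and flat of degree $2$.
\item\label{qb} $L$ is a line bundle with $\pi^*L\cong\O_U(1)$, and $L^m$ is the
kernel of $D$ on $\O_U(m)$. In particular, $V\subset\H^0(Y,L^4)$.
\item\label{qc} For each closed point $P\in Y$, the map
$V\to L^4\otimes\O_{Y,P}/\m_P^2$ is surjective.
\end{enumerate}
\end{prop}

By symmetry it is enough to work on $U_{01}$. Let $A=S[1/p_{01}]$, and let
$B\subset A$ be the kernel of $D$. Note that $x_0$ is a unit of $A$. The
elements
\[ t=\frac{x_0x_1}{p_{01}}\in A_{-1},\qquad u=\frac{p_{01}}{x_0^2}\in A_1 \]
satisfy $Dt=1$ and $Du=0$, and $u$ is a unit of $B$.

\begin{lem}\label{lem:free}
We have $A=B\oplus Bt$ and $B=B_0[u,u^{-1}]$.
\end{lem}

\begin{proof}
For $a\in A$ we have $a=D(ta)+tDa$, where $D(ta)$ and $Da$ lie in $B$. If
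$b+b't=0$ with $b,b'\in B$, then applying $D$ gives $b'=0$, and so $b=0$. The
second statement holds because $B$ is a graded ring with a unit of degree $1$.
\end{proof}

Put $z_i=x_i/x_0$ for $1\leq i\leq n+1$. Then
\[ A_0=k\bigl[z_1,\dots,z_{n+1},(z_1^2+z_1)^{-1}\bigr],\qquad
Dz_i=x_0(z_i^2+z_i). \]
Moreover $u=Dz_1$ and $tu=z_1$, so Lemma~\ref{lem:free} gives
\begin{equation}\label{eq:basis}
A_0=B_0\oplus B_0z_1.
\end{equation}
The following elements, where $2\leq i\leq n+1$, belong to $B_0$:
\[ y=z_1^2,\qquad y_i=z_i^2,\qquad
s_i=\frac{Dz_i}{u}=\frac{z_i^2+z_i}{z_1^2+z_1}. \]
The definition of $s_i$ can be rewritten as
\begin{equation}\label{eq:zi}
z_i=(y_i+s_iy)+s_iz_1.
\end{equation}

\begin{lem}\label{lem:coord}
The $k$-algebra $B_0$ is smooth of dimension $n+1$. The differentials
$dy,ds_2,\dots,ds_{n+1}$ form a basis of $\Omega^1_{B_0/k}$, and
$dy_i=s_i^2\,dy$.
\end{lem}

\begin{proof}
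Let $B'\subset B_0$ be the $k$-subalgebra generated by $y$, $(y^2+y)^{-1}$ and
all $y_i$ and $s_i$. The subring $B'+B'z_1$ of $A_0$ contains every $z_i$ by
\eqref{eq:zi}. It also contains $(z_1^2+z_1)^{-1}=(y+z_1)/(y^2+y)$, so it equals
$A_0$. Comparison with \eqref{eq:basis} shows that $B'=B_0$.

Squaring \eqref{eq:zi} gives the relation $y_i=(y_i+s_iy)^2+s_i^2y$ in $B_0$,
whence $dy_i=s_i^2\,dy$. Thus $\Omega^1_{B_0/k}$ is generated by the $n+1$
elements $dy,ds_2,\dots,ds_{n+1}$. Since $B_0$ is a finitely generated domain of
dimension $n+1$, this module has generic rank $n+1$. The generators therefore
form a basis, and $B_0$ is smooth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quot}]
The ring $B_0$ contains all squares of elements of $A_0$, and taking the kernel
of $D$ commutes with inverting a square. Hence the open subspace $U_{01}$ of $Y$
is $\Spec(B_0)$. Parts~(\ref{qa}) and~(\ref{qb}) now follow from
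Lemmas~\ref{lem:free} and~\ref{lem:coord}, with $u$ as a local generator of $L$.

For (\ref{qc}), trivialise $L^4$ on $\Spec(B_0)$ by $x_0^4$. The elements
$D(x_0^3)=x_0^4$ and $D(x_0^2x_1)=x_0^2x_1^2$ of $V$ become the functions $1$
and $y$. For $i\geq 2$, the element
$D(x_0x_1x_i)=x_0x_1x_i(x_0+x_1+x_i)$ becomes
\begin{align*}
q_i&=z_1(z_i+z_i^2)+yz_i\\
&=s_iz_1(z_1+y)+y(y_i+s_iy+s_iz_1)\\
&=(y^2+y)s_i+yy_i.
\end{align*}
By Lemma~\ref{lem:coord}, we have $dq_i\equiv(y^2+y)\,ds_i$ modulo $dy$. As
$y^2+y$ is a unit, $dy,dq_2,\dots,dq_{n+1}$ form a basis of $\Omega^1_{B_0/k}$.
Hence $1,y,q_2,\dots,q_{n+1}$ span $\O_{Y,P}/\m_P^2$ for every closed point $P$
of $\Spec(B_0)$.
\end{proof}

\section{Smooth quotients of quartics}\label{sec:quartic}

For $0\neq f\in V$, let $Z\subset\P$ be the quartic hypersurface $f=0$, and let
$X\subset Y$ be the zero scheme of $f$ viewed as a section of $L^4$.

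\begin{prop}\label{prop:smooth}
For all $f$ in a dense open subset of $V$, the following hold.
\begin{enumerate}
\item $Z$ is integral and contained in $U$, and $\pi$ restricts to a finite flat
homeomorphism $Z\to X$ of degree $2$.
\item $X$ is a smooth projective variety of dimension $n$. The restriction of
$L$ to $X$ is ample, with top self-intersection number $2$.
\end{enumerate}
\end{prop}

\begin{proof}
We impose three conditions on $f$.

First, $f$ does not vanish at any point of the finite set $\P^{n+1}(\F_2)$. This
is a non-empty open condition, because $V$ contains every $x_i^4$.

Second, $f$ is not a square in $S$. The squares form a linear subspace of $S_4$
which does not contain $D(x_0x_1x_2)$, so this is also a non-empty open
condition on $V$.

Third, $X$ is smooth of dimension $n$. By Proposition~\ref{prop:quot}(\ref{qc}),
the pairs $(P,f)\in Y\times V$ such that $f$ vanishes to order at least $2$ at
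$P$ form a vector bundle of rank $\dim V-(n+2)$ over $Y$. Its total space has
dimension $\dim V-1$, and so does not dominate $V$. Thus the third condition
holds on a dense open subset.

Under these conditions, $Z\subset U$ is the scheme-theoretic preimage of $X$, so
$Z\to X$ is a finite flat homeomorphism of degree $2$. A hypersurface in $\P$ is
connected. Hence $X$ is connected and smooth, and therefore irreducible. Then
$Z$ is irreducible, so $f=g^e$ with $g$ irreducible and $e$ dividing $4$. Since
$f$ is not a square, $e=1$ and $Z$ is integral.

The sections $x_i^2$ generate $L^2$ and define a morphism $\psi\colon Y\to U$.
The composition $\psi\circ\pi$ squares the coordinates; it is finite and the
preimage of $U_{ij}$ is $U_{ij}$. Since $\O_Y\subset\pi_*\O_U$, the morphism
$\psi$ is finite. The image $\psi(X)=\psi(\pi(Z))$ is closed in $\P$. Hence $X$
is finite over $\P$, so it is projective and $L^2|_X$ is ample. Finally,
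$2\,c_1(L|_X)^n=c_1(\O_Z(1))^n=4$.
\end{proof}

From now on we fix such an $f$, and use the letters $L$ and $\pi$ also for the
restrictions to $X$ and $Z$.

\begin{prop}\label{prop:form}
There is a non-zero map $\theta\colon L^2\to\Omega^1_X$.
\end{prop}

\begin{proof}
Locally on $Y$, choose a generator $u$ of $L$ and a section $t$ of $\O_U(-1)$
with $Dt=1$, as in Section~\ref{sec:quot}. Then $y=(tu)^2$ is a section of
$\O_Y$, and we define a local $\O_Y$-linear map $L^2\to\Omega^1_Y$ by
$u^2\mapsto dy$. Any other choice has the form $u'=\varepsilon u$ and $t'=t+b$,
where $\varepsilon$ is a unit of $\O_Y$ and $b$ is a section of $L^{-1}$. Then
\[ y'=(t'u')^2=\varepsilon^2y+(bu')^2. \]
Since $bu'$ is a section of $\O_Y$, we get $dy'=\varepsilon^2dy$. So the local
maps glue. Let $\theta$ be the induced map on $X$.

After permuting the coordinates, we may assume that $Z$ meets $U_{01}$. By
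\eqref{eq:basis}, the generic fibre of $Z\to X$ is the spectrum of
$k(X)[z_1]/(z_1^2-y)$. This is a field because $Z$ is integral, so $y$ is not a
square in $k(X)$. As $k$ is perfect, it follows that $dy\neq0$ in
$\Omega^1_{k(X)/k}$. Thus $\theta\neq0$.
\end{proof}

\section{Line bundles and their cohomology}\label{sec:coh}

Let $R=S/(f)$. Since $Df=0$, the derivation $D$ acts on $R$ and on the sheaf of
graded rings $\bigoplus_{m\in\Z}\O_Z(m)$. By Lemma~\ref{lem:free},
\begin{equation}\label{eq:modf}
A/fA=B/fB\oplus(B/fB)\,t,
\end{equation}
so the kernel of $D$ on $\O_Z(m)$ is the line bundle $L^m$ on $X$. We identify
the topological spaces of $X$ and $Z$, and regard $\O_Z$-modules as
$\O_X$-modules. Recall that
\begin{equation}\label{eq:acm}
\H^0(Z,\O_Z(m))=R_m,\qquad \H^i(Z,\O_Z(m))=0\quad(0<i<n)
\end{equation}
for all $m\in\Z$.

\subsection{The Picard group}

Let $\Lambda\subset S_1$ be the $\F_2$-span of the $x_i$. For
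$\lambda=\sum a_ix_i\in S_1$, put $D_\lambda(a)=Da+\lambda a$. The operator
$D_\lambda^2$ is multiplication by
\[ D\lambda+\lambda^2=\sum(a_i+a_i^2)x_i^2, \]
which is zero if and only if $\lambda\in\Lambda$. For $m\in\Z$ and
$\lambda\in\Lambda$, define an $\O_X$-module
\[ M_{m,\lambda}=\ker\bigl(D_\lambda\colon\O_Z(m)\to\O_Z(m+1)\bigr). \]
In particular, $M_{m,0}=L^m$.

\begin{lem}\label{lem:res}
The sheaf $M_{m,\lambda}$ is a line bundle on $X$, the natural map
$\pi^*M_{m,\lambda}\to\O_Z(m)$ is an isomorphism, and the sequence
\[ 0\lra M_{m,\lambda}\lra\O_Z(m)\xrightarrow{D_\lambda}\O_Z(m+1)
\xrightarrow{D_\lambda}\O_Z(m+2)\lra\cdots \]
is exact.
\end{lem}

\begin{proof}
We may work on $U_{01}$. For every $a\in A/fA$ we have
\[ a=D_\lambda(ta)+tD_\lambda(a), \]
which proves exactness. Let $N$ be the kernel of $D_\lambda$ on $A/fA$. The same
identity, together with $D_\lambda(tb)=b$ for $b\in N$, shows that
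$(b,b')\mapsto b+tb'$ is a bijection $N\oplus N\to A/fA$. In view of
\eqref{eq:modf}, this means that $N\otimes_{B/fB}A/fA\to A/fA$ is an
isomorphism. Since $B$ has a unit of degree $1$, taking the degree $m$ part
gives $\pi^*M_{m,\lambda}\cong\O_Z(m)$. Then $M_{m,\lambda}$ is invertible
because $\pi$ is faithfully flat.
\end{proof}

\begin{prop}\label{prop:pic}
The map $(m,\lambda)\mapsto M_{m,\lambda}$ is an isomorphism of groups
$\Z\oplus\Lambda\to\Pic(X)$.
\end{prop}

\begin{proof}
By the Leibniz rule, multiplication defines a map
$M_{m,\lambda}\otimes M_{m',\lambda'}\to M_{m+m',\lambda+\lambda'}$. It is an
isomorphism after pullback to $Z$, hence an isomorphism. So our map is a
homomorphism. If $M_{m,\lambda}$ is trivial, then $m=0$ and $D_\lambda$ kills a
non-zero constant, so $\lambda=0$.

For surjectivity we use Grothendieck's Lefschetz theorem: the Picard group of a
complete intersection of dimension at least $3$ in projective space, with
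arbitrary singularities, is generated by $\O(1)$
\cite[Expos\'e XII, Corollaire 3.7]{SGA2}. Let $M$ be a line bundle on $X$.
After twisting by a power of $L$, we may fix an isomorphism $\pi^*M\cong\O_Z$.
Since $D$ is $\O_X$-linear, we have the operator $1\otimes D$ on
\[ M\otimes_{\O_X}\bigoplus_m\O_Z(m)\cong\bigoplus_m\O_Z(m). \]
Let $\nabla$ be the corresponding operator on the right-hand side. It has degree
$1$ and square zero, it satisfies $\nabla(ab)=(Da)b+a\nabla(b)$, and its kernel
in degree $0$ is isomorphic to $M$. Hence $\nabla=D_\lambda$, where
$\lambda=\nabla(1)\in R_1=S_1$. The equality $\nabla^2(1)=0$ says that
$D\lambda+\lambda^2=0$ in $R_2=S_2$. Thus $\lambda\in\Lambda$ and
$M\cong M_{0,\lambda}$.
\end{proof}

\subsection{Cohomology}

For $\lambda\in\Lambda$, we view $(S,D_\lambda)$ and $(R,D_\lambda)$ as cochain
complexes, graded by the degree of polynomials. The calculation for $S$ below is
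familiar in topology: $D$ is the Steenrod square ${\rm Sq}^1$ on the mod $2$
cohomology of a product of infinite real projective spaces.

\begin{lem}\label{lem:complex}
The space $\H^j(R,D_\lambda)$ has dimension $1$ if $\lambda=0$ and
$j\in\{0,3\}$, and is zero otherwise.
\end{lem}

\begin{proof}
The complex $(S,D)$ is the tensor product of the complexes $k[x_i]$ with
differential $x_i^r\mapsto rx_i^{r+1}$. Each of these has cohomology $k$,
concentrated in degree $0$. By the K\"unneth formula, so does $(S,D)$.

We have $D\ell=\ell^2$ for all $\ell\in\Lambda$, so $D$ commutes with
$\GL_{n+2}(\F_2)$. To compute the cohomology of $(S,D_\lambda)$ for
$\lambda\neq0$, we may therefore take $\lambda=x_0$. The factor $k[x_0]$ now has
differential $x_0^r\mapsto(r+1)x_0^{r+1}$ and is acyclic. Hence
$(S,D_\lambda)$ is acyclic.

Multiplication by $f$ commutes with $D_\lambda$. The exact sequence
$0\to S(-4)\to S\to R\to0$ thus gives exact sequences
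\[ \H^{j-4}(S,D_\lambda)\to\H^j(S,D_\lambda)\to\H^j(R,D_\lambda)\to
\H^{j-3}(S,D_\lambda)\to\H^{j+1}(S,D_\lambda). \]
The two outer arrows are zero, since their source and target are never both
non-zero. The lemma follows.
\end{proof}

\begin{prop}\label{prop:coh}
For $0<i<n$, the space $\H^i(X,M_{m,\lambda})$ has dimension $1$ if $\lambda=0$
and $m+i\in\{0,3\}$, and is zero otherwise. Moreover, $h^0(X,L)=0$ and
$h^0(X,L^2)=n+2$.
\end{prop}

\begin{proof}
The resolution of Lemma~\ref{lem:res} gives a first quadrant spectral sequence
\[ E_1^{a,b}=\H^b(Z,\O_Z(m+a))\Longrightarrow\H^{a+b}(X,M_{m,\lambda}). \]
By \eqref{eq:acm}, only the rows $b=0$ and $b=n$ can be non-zero. Therefore
\[ \H^i(X,M_{m,\lambda})\cong E_2^{i,0}=\H^{m+i}(R,D_\lambda)
\qquad(0<i<n), \]
and we apply Lemma~\ref{lem:complex}.

For $m=1,2$, the space $\H^0(X,L^m)$ is the kernel of $D$ on $R_m$, which equals
$D(R_{m-1})$ by Lemma~\ref{lem:complex}. This is zero for $m=1$, and has the
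basis $x_0^2,\dots,x_{n+1}^2$ for $m=2$.
\end{proof}

\begin{cor}\label{cor:can}
We have $\omega_X\cong L^{3-n}$.
\end{cor}

\begin{proof}
Consider the $\O_X$-bilinear pairing $\O_Z\times\O_Z\to L$ given by
$(a,b)\mapsto D(ab)$. On $U_{01}$, its matrix in the basis $1,z_1$ is
$\left(\begin{smallmatrix}0&u\\u&0\end{smallmatrix}\right)$, so it is perfect.
It identifies the relative dualising sheaf
$\mathcal{H}om_{\O_X}(\O_Z,\O_X)$ with $\pi^*L^{-1}$ as an $\O_Z$-module. Hence
$\omega_Z\cong\pi^*(\omega_X\otimes L^{-1})$. By adjunction
$\omega_Z\cong\O_Z(2-n)$, so $\pi^*\omega_X\cong\O_Z(3-n)$.

By Proposition~\ref{prop:pic}, $\omega_X\cong M_{3-n,\lambda}$ for some
$\lambda\in\Lambda$. Proposition~\ref{prop:coh} gives $\H^1(X,L^{-1})\neq0$, so
$\H^{n-1}(X,M_{4-n,\lambda})\neq0$ by Serre duality. A second application of
Proposition~\ref{prop:coh} shows that $\lambda=0$.
\end{proof}

\section{Free curves and deformations}

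\subsection{Obstructions to free curves}

In this subsection, $W$ is a smooth projective variety over an algebraically
closed field of any characteristic $p>0$. The next two lemmas are well known;
compare \cite[Sections V.5 and II.6]{Kol96}.

\begin{lem}\label{lem:nofree}
If there is a non-zero map $N\to\Omega^1_W$ with $N$ an ample line bundle, then
$W$ contains no free rational curve.
\end{lem}

\begin{proof}
The dual map $T_W\to N^{-1}$ is surjective on a dense open subset of $W$. If $W$
contains a free rational curve, then the free deformations of this curve cover a
dense subset of $W$; see \cite[Section II.3]{Kol96}. We thus find a free curve
$g\colon\P^1\to W$ for which $g^*T_W\to g^*N^{-1}$ is non-zero. But a globally
generated bundle on $\P^1$ has no non-zero map to a line bundle of negative
degree.
\end{proof}

\begin{lem}\label{lem:frob}
Suppose that $\dim W\geq2$ and $\H^1(W,N^{-1})\neq0$ for some ample line bundle
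$N$. Then $W$ contains no free rational curve.
\end{lem}

\begin{proof}
By Serre duality and Serre vanishing, $\H^1(W,N^{-r})=0$ for large $r$.
Replacing $N$ by $N^{p^e}$ for a suitable $e\geq0$, we may assume that
$\H^1(W,N^{-1})\neq0$ and $\H^1(W,N^{-p})=0$. Let $F$ be the absolute Frobenius,
and tensor the exact sequence
\[ 0\lra\O_W\lra F_*\O_W\xrightarrow{\ d\ }\mathcal B\lra0,
\qquad \mathcal B\subset F_*\Omega^1_W, \]
with $N^{-1}$. The long exact sequence shows that
\[ 0\neq\H^0(W,\mathcal B\otimes N^{-1})\subset
\H^0(W,\Omega^1_W\otimes N^{-p}). \]
Now apply Lemma~\ref{lem:nofree}.
\end{proof}

For fourfolds, this yields a purely numerical obstruction.

\begin{prop}\label{prop:chi}
A smooth Fano fourfold $W$ with $\chi(\O_W)\leq0$ is not separably rationally
connected.
\end{prop}

\begin{proof}
The hypothesis forces $\H^1(W,\O_W)\neq0$ or $\H^3(W,\O_W)\neq0$. In the first
case we use the theorem of Gounelas \cite{Gou14} that $\H^1(\O)$ vanishes on
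every smooth projective separably rationally connected variety. In the second
case, $\H^1(W,\omega_W)\neq0$ by Serre duality, and Lemma~\ref{lem:frob} applies
with $N=\omega_W^{-1}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main3}]
Take $X$ and $L$ from Proposition~\ref{prop:smooth}. The canonical bundle is
given by Corollary~\ref{cor:can}. Part~(\ref{m3a}) is
Proposition~\ref{prop:pic}, and parts~(\ref{m3b}) and~(\ref{m3c}) then follow
from Proposition~\ref{prop:coh}. Part~(\ref{m3d}) follows from
Proposition~\ref{prop:form} and Lemma~\ref{lem:nofree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $n=4$ in Theorem~\ref{main3}. Then $\omega_X^{-1}\cong L$ is ample. The
degree, the Picard group and statements (1) and (3) are read off directly. So is
(2), once we note that $\H^4(X,\O_X)$ is dual to $\H^0(X,L^{-1})=0$. In
particular, $\chi(\O_X)=0$.

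Suppose that $X$ lifts to characteristic zero. Ampleness is an open condition
and the Euler characteristic is constant in flat proper families. The generic
fibre would therefore be a Fano variety in characteristic zero with
$\chi(\O)=0$, whereas Kodaira vanishing gives $\chi(\O)=1$.

Finally, by \cite[Corollaire 2.8]{DI87}, a smooth projective variety of
dimension at least $2$ over $k$ which lifts to $W_2(k)$ satisfies
$\H^1(N^{-1})=0$ for every ample line bundle $N$. Since $\H^1(X,L^{-1})\neq0$,
there is no such lifting of $X$. This proves~(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Since $T$ is connected, every geometric fibre has $\chi(\O)=0$. As above, this
excludes fibres of characteristic zero. Proposition~\ref{prop:chi} then applies
to every geometric fibre.
\end{proof}

\begin{rem}
In Theorem~\ref{main2}, all geometric fibres over some open neighbourhood of the
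given point of $T$ contain no free rational curve. Indeed, $\H^1(\O)=0$ on these
fibres by semicontinuity. Hence $\H^3(\O)\neq0$, and Lemma~\ref{lem:frob}
applies.
\end{rem}

\begin{rem}
For every $n\geq4$, the variety $X$ of Theorem~\ref{main3} is Fano of index
$n-3$ with $\chi(\O_X)=0$ and $\H^1(X,L^{-1})\neq0$. The proof of
Theorem~\ref{main1}(4) thus applies to it unchanged. Taking global sections of
$\theta$ shows in addition that $h^0(X,\Omega^1_X)\geq n+2$, although
$\H^1(X,\O_X)=0$.
\end{rem}

\end{document}
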